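\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cInd}{\operatorname{c-Ind}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Compact Induction for $p$-adic Groups and their Nonlinear Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible supercuspidal representation of a finite central extension of a reductive $p$-adic group is compactly induced from the stabilizer of a point in the building, and we single out an inducing datum which is unique up to conjugacy. No condition is placed on the depth, the group, the residue characteristic or the degree of the cover. For the trivial cover, this is the compact induction conjecture. We also attach a type to every Bernstein component, and we treat the metaplectic group $Mp_{2n}$ in all residue characteristics.
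\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Every irreducible representation of a reductive $p$-adic group embeds in one that is parabolically induced from a supercuspidal representation, and the same holds for finite central extensions of such groups. Supercuspidal representations are in turn constructed by induction from open subgroups which are compact modulo the center. The \emph{compact induction conjecture} asserts that all irreducible supercuspidal representations arise in this way; see \cite{JW} for a recent account.

For linear groups, the conjecture was proved in depth zero by Moy--Prasad \cite{MP2} and Morris \cite{Mor}. In arbitrary depth, the known cases include $GL_n$ and its inner forms (Bushnell--Kutzko \cite{BK1}, S\'echerre--Stevens \cite{SS}) and classical groups with $p\neq 2$ (Stevens \cite{Ste}). For tamely ramified groups, Fintzen \cite{Fin}, improving on Kim \cite{Kim}, showed that Yu's construction \cite{Yu} is exhaustive when $p$ does not divide the order of the Weyl group. With Kim--Yu \cite{KY}, this also gives types for all Bernstein components in that range. Weissman \cite{Wei} proved the conjecture in relative rank one, for all $p$.

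Less is known for covers. Howard and Weissman \cite{HW} classified the genuine supercuspidal representations of depth zero, for Brylinski--Deligne covers of degree prime to $p$. Zou \cite{Zou} treated all depths for such covers of $GL_r$, and the rank one theory of Johnson and Weissman \cite{JW} allows covers. For double covers in residue characteristic two, Karasiewicz and Takeda \cite{KT} have studied types of minimal depth.

In this paper we remove all of these restrictions. Let $\tilde G$ be any finite central extension of any connected reductive group over a nonarchimedean local field, and take coefficients in any algebraically closed field of characteristic different from $p$. We show that every cuspidal representation $V$ of $\tilde G$ has a canonical decomposition $V=\bigoplus_x V_x$, indexed by the points of the reduced building (Theorem \ref{Decomp}). If $V$ is irreducible, it is therefore compactly induced from the stabilizer of a point. We characterize the inducing data that occur, and prove that they are unique up to conjugacy (Theorem \ref{Main}). Over $\C$, every Bernstein component has a type (Theorem \ref{Types}). The last section specializes to the metaplectic group.

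The proof uses only the Moy--Prasad filtration and the geometry of the building. To an irreducible representation of a filtration subgroup at $x$, and to a level $t$, we attach the set of directions at $x$ whose unipotent radical, cut off at level $t$, fixes a nonzero vector. We call the representation \emph{polystable} if each of these sets contains an opposite of each of its elements. The sets are then convex, every nonzero representation of $\tilde G$ contains a polystable representation, and the intertwining of polystable representations is easy to control. Our classification is not explicit in the way that those of \cite{BK1} and \cite{Yu} are: we do not list the polystable representations, nor do we compute Hecke algebras.

Several ingredients come from earlier work. The plan of moving a point in the building to improve a $K$-type is that of Moy--Prasad \cite{MP1}, \cite{MP2}. The induction in Section \ref{Iwa} is due to Dat \cite{Dat}, Crisp \cite{Cri} and Crisp--Meir--Onn \cite{CMO}. Complete reducibility in spherical buildings is Serre's notion \cite{Ser}, and Proposition \ref{Geom} is a variant of his criteria. Proposition \ref{Levi} is modeled on Luna's criterion for closed orbits, in the rational form of \cite{BHMR}. Proposition \ref{Cross} adapts an argument of Howlett--Lehrer \cite{HL}, which was used for $p$-adic groups in \cite{Dat}. We prove what we need of these results.

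\section{Structure Theory}

The groups under study are the following.
\begin{itemize}
\item $F$ is a nonarchimedean local field, of any characteristic, with residue characteristic $p$.
\item $G$ is the group of $F$-points of a connected reductive $F$-group. Parabolic and Levi subgroups are groups of $F$-points as well.
\item $1\to\mu\to\tilde G\to G\to1$ is a central extension of locally profinite groups, with $\mu$ finite. The preimage of $H\subset G$ is $\tilde H$.
\end{itemize}
Representations are subject to the following conventions.
\begin{itemize}
\item They are smooth, over an algebraically closed field $R$ of characteristic $\neq p$.
\item A character $\epsilon\colon\mu\to R^\times$ is fixed, and all representations of groups containing $\mu$ are $\epsilon$-genuine: $\mu$ acts through $\epsilon$. We write $\Irr(H)$ for the classes of irreducible ones, and ${}^g\sigma$ for a conjugate of $\sigma$.
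\item If $N$ is pro-$p$, then $e_N$ is the averaging projection onto the $N$-invariants.
\item If $J/\mu$ is pro-$p$, or if $J$ is compact and $R=\C$, then representations of $J$ are semisimple. For $\sigma\in\Irr(J)$, we write $e_\sigma$ for the projection of $V$ onto its isotypic component $V[\sigma]$.
\end{itemize}

\subsection{Groups and buildings}

Let $\B$ be the reduced building of $G$. The stabilizer $G_x$ of $x\in\B$ is open and compact modulo the center. An apartment $\A$ is an affine space under a Euclidean space $\aaa$. A vector $\lambda\in\aaa$ determines a parabolic subgroup $P_\lambda=M_\lambda U_\lambda$, the roots in $U_\lambda$ being those with $\alpha(\lambda)>0$. Every parabolic subgroup arises in this way from an apartment through any given point.

The \emph{face} of $\lambda$ is $\{\eta:P_\eta=P_\lambda\}$. Its linear span $\aaa_\lambda$ is a union of closed faces, and is called a \emph{flat}. We write $\eta\succeq\lambda$ if $P_\eta\subset P_\lambda$, in which case $U_\eta=U_\lambda(U_\eta\cap M_\lambda)$. For any $\eta\in\aaa$, we have $\eta+c\lambda\succeq\lambda$ when $c$ is large.

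Let $G_{x,s}$, $s\geq0$, be the Moy--Prasad filtration of the parahoric subgroup $G_{x,0}$. We use the following standard facts; see \cite[\S\S6.4, 7.4]{BT}, \cite{MP1}, \cite{MP2} and \cite[\S13.2]{KP}. The gradient of an affine root $\psi$ is denoted by $\dot\psi$.
\begin{enumerate}
\item[(S1)] We have $gG_{x,s}g^{-1}=G_{gx,s}$ and $[G_{x,0+},G_{x,s}]\subset G_{x,s+}$ for $s>0$. The group $G_{x,0+}$ is open and pro-$p$, and fixes every facet whose closure contains $x$. The filtration is constant on intervals $(s_i,s_{i+1}]$, for a discrete set of $s_i$.
\item[(S2)] For $x\in\A$, the group $G_{x,s}$ is generated by the affine root groups $U_\psi$ with $\psi(x)\geq s$, and a subgroup $Z_s$ of $\bigcap_{\lambda\in\aaa} M_\lambda$ which fixes $\A$ and is independent of $x$. The group $U_\psi$ fixes the half-apartment $\psi\geq0$. Those generators with $\dot\psi(\lambda)>0$ generate $U_\lambda\cap G_{x,s}$, and $U_\lambda\cap G_x=U_\lambda\cap G_{x,0}$. For $s>0$, the set $G_{x,s}$ is the direct product, in any order, of $Z_s$ and its intersections with the root groups of the nondivisible roots.
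\item[(S3)] For fixed $x$, the values $\psi(x)$ form a discrete periodic subset of $\R$.
\item[(S4)] Any two facets lie in an apartment. The group generated by the $U_\psi$ with $\psi\geq0$ on a nonempty set $\Omega\subset\A$ is transitive on the apartments containing $\Omega$.
\end{enumerate}

For $M=M_\lambda$, let $\B(M)\subset\B$ be the union of the apartments of the maximal split tori of $M$. It is the product of $\aaa_\lambda$ and the reduced building of $M$. The Moy--Prasad subgroups $M_{x,s}$ equal $M\cap G_{x,s}$ for $s>0$, and do not change when $x$ is translated by $\aaa_\lambda$.

\subsection{Splittings}

The groups $U_\lambda$ lift canonically to $\tilde G$ (cf.\ \cite[Appendix I]{MW}). Indeed, let $a$ be an element of the split center of $M_\lambda$ which contracts $U_\lambda$. Near the identity, the cover has a splitting compatible with conjugation by $a$. So each $u\in U_\lambda$ has exactly one preimage $\tilde u$ with $a^n\tilde ua^{-n}\to1$. This gives a continuous splitting, normalized by $P_\lambda$. An element of the maximal split torus which contracts a root group in $U_\lambda$ normalizes its lift, and hence contracts the lift too. Thus the splittings agree on root groups, and they are compatible with conjugation by $G$.

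We regard $U_\lambda$ as a subgroup of $\tilde G$, and put
$$U_{\lambda,x,s}=U_\lambda\cap G_{x,s},\qquad K_{x,s}=\tilde G_{x,s}\quad(s>0),\qquad K_x=K_{x,0+}.$$
We never need the cover to split over $G_{x,s}$. With $M=M_\lambda$, there is an Iwahori decomposition $K_{x,s}=U_{-\lambda,x,s}\tilde M_{x,s}U_{\lambda,x,s}$. For small $\delta>0$, (S2) shows that the Iwahori decompositions at $x+\delta\lambda$ are
\begin{equation}\label{move}
K_{x+\delta\lambda,s}=U_{-\lambda,x,s+}\,\tilde M_{x,s}\,U_{\lambda,x,s},\qquad
K_{x+\delta\lambda}=U_{-\lambda,x,0+}\,\tilde M_{x,0+}\,U_{\lambda,x,0}.
\end{equation}

\subsection{Germs}

A vector $\lambda$, in an apartment through $x$, defines a ray $t\mapsto x+t\lambda$. Let $T_x$ be the set of germs of such rays; we often write $\lambda$ for the germ as well. Then $T_x$ is the cone over a spherical building \cite[\S4.2]{KL}, whose apartments and facets come from the spaces $\aaa$ and their faces. Any two germs lie in a common apartment, and they are \emph{opposite} if they are $\lambda$ and $-\lambda$ there. The group $K_x$ acts trivially on $T_x$.

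\begin{prop}\label{Germs}
Let $\lambda$ be a vector in an apartment $\A$ through $x$.
\begin{enumerate}
\item Every ray from $x$ with the same germ as $\lambda$ is $K_x$-conjugate to the ray $\lambda$.
\item Every apartment containing the germs $\lambda$ and $-\lambda$ has a $K_x$-conjugate which is an apartment of $\B(M_\lambda)$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), apply (S4) to a common initial segment. Each of the generators $U_\psi$ either fixes the ray $\lambda$, or has $\dot\psi(\lambda)<0$ and lies in the normal subgroup $G_{x,0+}$ of $G_x$.

For (2), we may assume by (1) that the apartment contains the ray $-\lambda$. The opposite ray in it is a $K_x$-conjugate of the ray $\lambda$, hence a $U_{-\lambda,x,0+}$-conjugate by the Iwahori decomposition. As $U_{-\lambda,x,0+}$ fixes the ray $-\lambda$, a further conjugate of the apartment contains the line $x+\R\lambda$. Its torus then lies in $P_\lambda\cap P_{-\lambda}=M_\lambda$.
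\end{proof}

Call $C\subset T_x$ \emph{saturated} if it is a union of closed faces, and contains $\aaa_\lambda$ whenever it contains $\lambda$ and $-\lambda$. Call $C$ \emph{completely reducible} if every germ in $C$ has an opposite in $C$.

\begin{prop}\label{Geom}
Let $C\subset T_x$ be saturated and convex.
\begin{enumerate}
\item If some germ $\eta$ in a maximal face of $C$ has an opposite in $C$, then $C$ is completely reducible.
\item If $C$ is completely reducible, then any two of its germs lie in a flat contained in $C$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $C\neq\{0\}$, and work in the unit sphere of $T_x$. This is a CAT(1) space, so points at distance less than $\pi$ are joined by a unique geodesic, and local geodesics of length at most $\pi$ are geodesics \cite[II.1.4]{BH}.

(1) There is a flat $\aaa_\eta\subset C$ through $\eta$, and $C$ coincides with it near $\eta$, by maximality. Let $\xi\in C$ be neither equal nor opposite to $\eta$. The geodesic from $\xi$ to $\eta$ lies in $C$, so its last piece lies in $\aaa_\eta$. Prolong it inside $\aaa_\eta$ to total length $\pi$. The endpoint lies in $C$ and is opposite to $\xi$.

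(2) Since flats are unions of closed faces, it suffices to treat germs $\eta_1,\eta_2$ in maximal faces, neither equal nor opposite. The proof of (1) gives a geodesic in $C$ from $\eta_1$, through $\eta_2$, to an opposite $\eta_1'$. Its first piece lies in the face of $\eta_1$. In an apartment containing $\eta_1$ and $\eta_1'$, the flat $\aaa_{\eta_1}\subset C$ contains a geodesic from $\eta_1$ to $\eta_1'$ with the same first piece. The two geodesics coincide, so this flat contains $\eta_2$.
\end{proof}

\section{Genuine representations of arbitrary depth}

\subsection{Iwahori decompositions}\label{Iwa}

Let $J\supset\mu$ be a compact subgroup of $\tilde G$, with $J/\mu$ pro-$p$ or $R=\C$. Suppose that $J=N^-LN$ is an Iwahori decomposition: the product map is bijective, and $L\supset\mu$ normalizes the pro-$p$ groups $N$ and $N^-$.

\begin{prop}\label{iInd}
\begin{enumerate}
\item If $\theta\in\Irr(J)$ has $\theta^N\neq0$ and $\theta^{N^-}\neq0$, then these are irreducible representations of $L$, and $e_{N^-}$ and $e_N$ induce isomorphisms between them.
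\item For $\tau\in\Irr(L)$, there is a unique $i(\tau)\in\Irr(J)$ whose $N$-invariants and $N^-$-invariants are both isomorphic to $\tau$. It is the only constituent of $\Ind_{LN}^J\tau$ with nonzero $N^-$-invariants, and symmetrically.
\item Let $J'\subset J$ have an Iwahori decomposition whose factors are contained in those of $J$. If $\tau'\in\Irr(L')$ occurs in $\tau$, then $i(\tau')$ occurs in $i(\tau)$.
\end{enumerate}
\end{prop}
\begin{proof}
If $0\neq W\subset\theta^N$ is $L$-stable, then $N^-W$ spans $\theta$, so $e_{N^-}W=\theta^{N^-}$. The same holds with $N$ and $N^-$ exchanged, and (1) follows by counting dimensions.

The constituents of $\Ind_{LN}^J\tau$ are the $\theta$ with $\tau\subset\theta^N$. The $N^-$-invariants of $\Ind_{LN}^J\tau$ have dimension $\dim\tau$. So (1) implies (2).

For (3), the $J'$-span of $\tau'\subset i(\tau)^N$ is a quotient of $\Ind_{L'N'}^{J'}\tau'$. It is not killed by $e_{N^-}$, by (1), so it has invariants under $N'^-$. Now apply (2).
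\end{proof}

\begin{prop}\label{Indep}
Suppose that $J$ has an Iwahori decomposition with factors $J\cap U_{-\eta}$, $J\cap\tilde M_\eta$, $J\cap U_\eta$ for every $\eta\in\aaa_\lambda$. Then $i(\tau)$, for $\tau\in\Irr(J\cap\tilde M_\lambda)$, is the same for all parabolic subgroups with Levi factor $M_\lambda$. In particular, it has nonzero $(J\cap U_\eta)$-invariants for every $\eta\in\aaa_\lambda$.
\end{prop}
\begin{proof}
Write $N_\eta=J\cap U_\eta$, and let $\theta=i(\tau)$ be formed using $\lambda$. It suffices to treat $\lambda'$ in a chamber of $\aaa_\lambda$ adjacent to that of $\lambda$. Let $\nu$ be generic in the common wall, and put $N^\pm=N_{\pm\lambda}\cap\tilde M_\nu$. Then $N_{\pm\lambda}=N_{\pm\nu}N^\pm$ and $N_{\pm\lambda'}=N_{\pm\nu}N^\mp$. By Proposition \ref{iInd}(1), $\theta^{N_\nu}\cong\theta^{N_{-\nu}}$ as representations of $J\cap\tilde M_\nu$. Taking $N^\mp$-invariants gives $\theta^{N_{\pm\lambda'}}\cong\theta^{N_{\mp\lambda}}\cong\tau$.
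\end{proof}

When $J=K_{x,s}$ and $L=\tilde M_{x,s}$, with $M=M_\lambda$, we write $i_x(\tau)$ for $i(\tau)$.

\begin{prop}\label{Orbit}
Suppose that $\theta\in\Irr(K_{x,s})$ has $\tau=\theta^{U_{-\lambda,x,s}}\neq0$, and that a $K_x$-conjugate $\theta'$ of $\theta$ has $\tau'=\theta'^{\,U_{\lambda,x,s}}\neq0$. Then $\tau$ is irreducible, $\theta$ is $K_x$-conjugate to $i_x(\tau)$, and $\tau'$ is $\tilde M_{x,0+}$-conjugate to $\tau$.
\end{prop}
\begin{proof}
Write $\theta'={}^{umv}\theta$, with $u\in U_{\lambda,x,0+}$, $m\in\tilde M_{x,0+}$ and $v\in U_{-\lambda,x,0+}$. The element $v$ normalizes $U_{-\lambda,x,s}$, and centralizes $\tilde M_{x,s}$ modulo this group. So the $U_{-\lambda,x,s}$-invariants of ${}^v\theta$ are again $\tau$. Likewise, the $U_{\lambda,x,s}$-invariants of ${}^v\theta$ are ${}^{m^{-1}}\tau'$. Now apply Proposition \ref{iInd} to ${}^v\theta$.
\end{proof}

\subsection{Polystable types}

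Let $s>0$ and $\theta\in\Irr(K_{x,s})$. For $t\geq s$, let $C_t(\theta)\subset T_x$ be the set of germs of the rays $\lambda$ for which $\theta^{U_{\lambda,x,t}}\neq0$. By Proposition \ref{Germs}, the germ of a given ray $\lambda$ lies in $C_t(\theta)$ if and only if some $K_x$-conjugate of $\theta$ has nonzero $U_{\lambda,x,t}$-invariants.

The set $C_t(\theta)$ is unchanged if $\theta$ is replaced by a $K_x$-conjugate, or by a constituent of its restriction to $K_{x,t}$. It is saturated, by Propositions \ref{Orbit} and \ref{Indep}. It increases with $t$. It equals $T_x$ for large $t$, because $K_x$ has finitely many orbits on the parabolic subgroups. So only finitely many different sets $C_t(\theta)$ occur.

\begin{defn}
A representation $\theta\in\Irr(K_{x,s})$ is \emph{polystable} if $C_t(\theta)$ is completely reducible for all $t\geq s$. A \emph{polystable type} is a pair $(x,\sigma)$ with $\sigma\in\Irr(K_x)$ polystable; here $K_x=K_{x,s}$ for small $s>0$.
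\end{defn}

These notions are compatible with conjugation by $G$. If $\theta$ is polystable, so are the constituents of its restriction to $K_{x,t}$. The next proposition is the key to what follows.

\begin{prop}\label{Convex}
Let $\theta\in\Irr(K_{x,s})$, and suppose that $C_t(\theta)$ is completely reducible for all $t>s$. Then $C_t(\theta)$ is convex for all $t\geq s$.
\end{prop}
\begin{proof}
By descending induction, we may assume that $C_{s+}(\theta)$ is convex, and consider $C_s(\theta)$. Let $\xi,\eta\in C_s(\theta)$. By Proposition \ref{Geom}(2), they lie in a flat $\aaa_\lambda\subset C_{s+}(\theta)$. Put $M=M_\lambda$. By Proposition \ref{Orbit}, we may conjugate $\theta$ so that it contains $i_x(\tau_+)$, for some $\tau_+\in\Irr(\tilde M_{x,s+})$. Choose $\tau\in\Irr(\tilde M_{x,s})$ containing $\tau_+$, and put $\theta_0=i_x(\tau)$. Then $\theta_0$ contains $i_x(\tau_+)$ too, by Proposition \ref{iInd}(3). Moreover $\theta_0$ has nonzero $U_{\nu,x,s}$-invariants for all $\nu\in\aaa_\lambda$, by Proposition \ref{Indep}.

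The group $Q=K_{x,s}/K_{x,s+}$ is abelian and centralized by $K_x$. It acts on the nonzero space $\Hom_{K_{x,s+}}(\theta_0,\theta)$, and an eigenvector shows that $\theta\cong\theta_0\otimes\chi$ for a character $\chi$ of $Q$. The characters $\phi$ of $Q$ for which $\theta_0\otimes\phi$ is $K_x$-conjugate to $\theta_0$ form a group $H$. By (S2), $Q$ is the direct sum of the images of $Z_s$ and of the root groups. For a character $\phi$ and $\nu\in\aaa_\lambda$, let $\phi_\nu$ agree with $\phi$ on the summands with $\alpha(\nu)>0$, and be trivial on the others. We claim that
\begin{equation}\label{crit}
\nu\in C_s(\theta_0\otimes\phi)\iff\phi_\nu\in H.
\end{equation}
Since $\phi\phi_\nu^{-1}$ is $K_x$-invariant and trivial on $U_{\nu,x,s}$, the left side is equivalent to $\nu\in C_s(\theta_0\otimes\phi_\nu)$. This holds if $\phi_\nu\in H$. Conversely, suppose that it holds. The character $\phi_\nu$ is trivial on $K_{x,s}\cap\tilde P_{-\nu}$. So $\theta_0\otimes\phi_\nu$ and $\theta_0$ have the same $U_{-\nu,x,s}$-invariants, as representations of $K_{x,s}\cap\tilde M_\nu$. By Proposition \ref{Orbit} they are $K_x$-conjugate, which proves \eqref{crit}.

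If $\phi\in H$, the left side of \eqref{crit} holds for all $\nu\in\aaa_\lambda$. Hence $H$ is stable under all the maps $\phi\mapsto\phi_\nu$. By \eqref{crit} again, $\chi_\xi$ and $\chi_\eta$ lie in $H$. Let $\zeta$ be on the segment from $\xi$ to $\eta$. A root which is positive on $\zeta$ is positive on $\xi$ or on $\eta$. Therefore
$$\chi_\zeta=\bigl(\chi_\xi\cdot\chi_\eta\cdot((\chi_\xi)_\eta)^{-1}\bigr)_\zeta\in H,$$
and so $\zeta\in C_s(\theta)$.
\end{proof}

Let $M=M_\lambda$, $x\in\B(M)$ and $\tau\in\Irr(\tilde M_{x,s})$. Let $T_x(M)\subset T_x$ consist of the germs in $\B(M)$. Define $C_t^M(\tau)\subset T_x(M)$ as before, using rays $\eta$ in $\B(M)$ and the groups $U_{\eta,x,t}\cap\tilde M$. These sets are stable under translation by $\aaa_\lambda$. We say that $\tau$ is polystable if they are completely reducible for all $t\geq s$. This condition does not change when $x$ is translated by $\aaa_\lambda$.

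\begin{prop}\label{Levi}
The representation $\theta=i_x(\tau)$ is polystable if and only if $\tau$ is polystable.
\end{prop}
\begin{proof}
We first note that, for $t\geq s$ and $\eta\in T_x(M)$ with $\eta\succeq\lambda$ or $\eta\succeq-\lambda$,
\begin{equation}\label{star}
\eta\in C_t(\theta)\iff\eta\in C_t^M(\tau).
\end{equation}
By symmetry and Proposition \ref{iInd}(3), we may assume that $\eta\succeq\lambda$ and $t=s$. We have $U_\eta=U_\lambda(U_\eta\cap M)$. So the implication from right to left is clear, and the converse follows from the last assertion of Proposition \ref{Orbit}.

Suppose that $\theta$ is polystable, and let $\eta\in C_t^M(\tau)$. Adding a multiple of $\lambda$, we may assume that $\eta\succeq\lambda$. Then $\eta$ and $-\lambda$ lie in $C_t(\theta)$, hence in a flat contained in $C_t(\theta)$, by Propositions \ref{Convex} and \ref{Geom}. This flat contains $\lambda$, so we may take it in an apartment of $\B(M)$, by Proposition \ref{Germs}(2). It contains $c\lambda-\eta$, which is $\succeq\lambda$ for large $c$. By \eqref{star}, $c\lambda-\eta\in C_t^M(\tau)$, and so $-\eta\in C_t^M(\tau)$.

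Conversely, suppose that $\tau$ is polystable. By descending induction, assume that $C_{t'}(\theta)$ is completely reducible for $t'>t$. Then $C_t(\theta)$ is convex. Choose $\eta\in C_t^M(\tau)$ with $P_\eta\cap M$ of least dimension, and an opposite germ $-\eta\in C_t^M(\tau)$. Adding a multiple of $\lambda$ to $\eta$, we may assume that $\eta\succeq\lambda$ and $-\eta\succeq-\lambda$. Then $\pm\eta\in C_t(\theta)$ by \eqref{star}. Suppose that $\eta'\in C_t(\theta)$ and $\eta'\succeq\eta$. An apartment containing $\eta'$ and $-\lambda$ contains $\eta$ and $\lambda$, so it may be taken in $\B(M)$. By \eqref{star}, $\eta'\in C_t^M(\tau)$, and the choice of $\eta$ forces $P_{\eta'}=P_\eta$. Thus $\eta$ lies in a maximal face of $C_t(\theta)$, and Proposition \ref{Geom}(1) applies.
\end{proof}

\begin{cor}\label{Move}
Let $(x,\sigma)$ be a polystable type, and let $x'=x+\delta\xi$ with $\delta>0$ small, so that $K_{x'}=K_xU_{\xi,x,0}$. If $\sigma'\in\Irr(K_{x'})$ contains $\sigma$ and has nonzero $U_{\xi,x,0}$-invariants, then $(x',\sigma')$ is a polystable type.
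\end{cor}
\begin{proof}
The constituents of $\sigma'|_{K_x}$ are $U_{\xi,x,0}$-conjugate, so they all have $U_{\xi,x,0+}$-invariants. Hence $C_{0+}(\sigma)$ contains $\xi$, and therefore an opposite germ. Replacing the ray $\xi$ by a $K_x$-conjugate affects neither $x'$ nor the hypotheses. So we may assume that $\sigma=i_x(\tau)$, with respect to $M_\xi$. By \eqref{move} and Proposition \ref{iInd}, $\sigma'=i_{x'}(\tau)$. Now apply Proposition \ref{Levi} at $x$ and at $x'$.
\end{proof}

\begin{thm}\label{Exist}
Every nonzero representation $V$ of $\tilde G$ contains a polystable type.
\end{thm}
\begin{proof}
Say that $s>0$ is \emph{attained} if $V$ contains a polystable representation of $K_{x,s}$ for some $x$. Large $s$ are attained, since $C_t(\theta)=T_x$ for any $\theta$ and large $t$. Let $s_0\geq0$ be the infimum of the attained numbers. It is not attained, because $K_{x,s}=K_{x,s-\delta}$ for small $\delta>0$. The following two steps therefore show that $s_0=0$, and prove the theorem.

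\smallskip
\emph{Step 1: $V$ contains a polystable representation of $K_{x,s_0+}$ for some $x$.}

Choose $s_n\to s_0$, attained at points $x_n$. After conjugating and passing to a subsequence, the $x_n$ lie in one apartment and converge to a point $x$. By (S3), there is $\gamma>0$ such that distinct elements of $\Psi=\{0\}\cup\{\psi(x)\}$ differ by at least $\gamma$. Fix $t>s_0$, with $t\notin\Psi$ and $K_{x,t}=K_{x,s_0+}$. Take $n$ so large that $s_n\leq t$, and that $\lambda=x_n-x$ satisfies
$$|\alpha(\lambda)|<\min\{\gamma/2,\ \operatorname{dist}(t,\Psi)\}\quad\text{for all roots }\alpha.$$
Put $y=x_n$. Then $K_{y,t}=K_{x,t}$, with the same Iwahori decomposition, and $V$ contains a representation $\theta$ of this group which is polystable at $y$. We may assume that $\lambda\neq0$.

No affine root with $\dot\psi(\lambda)\neq0$ vanishes at $y$. So the germs $\pm\lambda\in T_y$ are tangent to the facet of $y$, and lie in every apartment through $y$. Each is therefore the only opposite of the other, and for $t'\geq t$ the set $C_{t'}(\theta)\subset T_y$ contains both or neither. Suppose that $C_t(\theta)$ contains neither, and let $t'$ be the largest level with this property. Both filtrations $U_{\lambda,y,\bullet}$ and $U_{-\lambda,y,\bullet}$ jump at $t'$. So there are affine roots with
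$$t'=\psi(x)+\dot\psi(\lambda)=\psi'(x)+\dot\psi'(\lambda),\qquad\dot\psi(\lambda)>0>\dot\psi'(\lambda).$$
This gives $0<\psi'(x)-\psi(x)<\gamma$, a contradiction. Hence $\pm\lambda\in C_t(\theta)$, and a $K_y$-conjugate of $\theta$ has the form $i_y(\tau)=i_x(\tau)$. It occurs in $V$, and it is polystable at $x$ by two applications of Proposition \ref{Levi}.

\smallskip
\emph{Step 2: if $s>0$ and $V$ contains a polystable representation of $K_{x,s+}$, then $s$ is attained.}

There is $\theta\in\Irr(K_{x,s})$ in $V$ such that $C_t(\theta)$ is completely reducible for all $t>s$. Choose a germ $\lambda$ in a maximal face of $C_s(\theta)$. We may assume that $\lambda\neq0$, since otherwise $\theta$ is polystable. Choose an opposite germ in $C_{s+}(\theta)$ and an apartment containing both, and put $M=M_\lambda$. After conjugation, $\theta$ has $U_{\lambda,x,s}$-invariants. Some conjugate ${}^{vq}\theta$, with $v\in U_{-\lambda,x,0+}$ and $q\in K_x\cap\tilde P_\lambda$, has $U_{-\lambda,x,s+}$-invariants. Replacing $\theta$ by ${}^q\theta$, we may assume that it has both kinds of invariants.

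Let $x'=x+\delta\lambda$, with $\delta>0$ small. By \eqref{move}, $K_{x,s+}\subset K_{x',s}\subset K_{x,s}=U_{-\lambda,x,s}K_{x',s}$. So the constituents of $\theta|_{K_{x',s}}$ are $U_{-\lambda,x,s}$-conjugate, and they all have $U_{-\lambda,x,s+}$-invariants. One of them also has $U_{\lambda,x,s}$-invariants. It is therefore $i_{x'}(\tau)$, for some $\tau\in\Irr(\tilde M_{x,s})$.

We show that $\tau$ is polystable. If $\tau_+$ is a constituent of $\tau|_{\tilde M_{x,s+}}$, then $i_x(\tau_+)$ occurs in $\theta$, by Proposition \ref{iInd}(3), and so is polystable. By Proposition \ref{Levi}, $C_t^M(\tau)$ is completely reducible for $t>s$. If $\eta\in C_s^M(\tau)$, then $\eta+c\lambda\in C_s(\theta)$ for large $c$, because $\tau\subset\theta^{U_{\lambda,x,s}}$. The maximality of the face of $\lambda$ forces $\eta\in\aaa_\lambda$. Hence $C_s^M(\tau)=\aaa_\lambda$, which is completely reducible. By Proposition \ref{Levi}, $i_{x'}(\tau)$ is polystable.
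\end{proof}

\begin{prop}\label{Intertwine}
Let $(x,\sigma)$ and $(y,\sigma')$ be polystable types with $x\neq y$, and let $\xi$ be a ray from $x$ whose germ points to $y$. Let $V$ be a representation of $\tilde G$, and $W\subset V[\sigma]$ a $K_x$-stable subspace. If $e_{\sigma'}W\neq0$, then $e_{U_{\xi,x,0}}W\neq0$.
\end{prop}
\begin{proof}
Put $H=K_x\cap K_y$. Since $e_{\sigma'}$ commutes with $H$, the restrictions of $\sigma$ and $\sigma'$ to $H$ have a common irreducible constituent $\kappa$. Let $\xi'$ be the germ at $y$ pointing to $x$. Let $d>0$ be the least positive value of a root on $y-x$; by (S4), it does not depend on the apartment.

Suppose that $\xi'\in C_t(\sigma')$. Choose an opposite germ in $C_t(\sigma')$, and an apartment containing this germ and $x$. There $y=x+\lambda$, and $\sigma'$ has nonzero $U_{\lambda,y,t}$-invariants. The Iwahori decomposition gives $K_y=U_{\lambda,y,0+}H$, and $U_{\lambda,y,0+}$ commutes with $e_{U_{\lambda,y,t}}$. Consequently,
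\begin{equation}\label{nonzero}
e_{U_{\lambda,y,t}}W'\neq0\quad\text{for every $H$-stable subspace }0\neq W'\subset V[\sigma'].
\end{equation}
If $t'>0$ and $t'\geq t-d$, then $U_{\lambda,x,t'}\subset H\cap U_{\lambda,y,t}$. Taking for $W'$ a copy of $\kappa$, we find that $\kappa$, and hence $\sigma$, has nonzero $U_{\lambda,x,t'}$-invariants. So $\xi'\in C_t(\sigma')$ implies $\xi\in C_{t'}(\sigma)$.

The same holds with $x$ and $y$ exchanged. Starting from a large $t$ and going back and forth, we find that $\xi'\in C_t(\sigma')$ for all $t>0$. Now apply \eqref{nonzero} with $K_{y,t}=K_y$ and $W'=e_{\sigma'}W$. It gives $e_{U_{\lambda,y,0+}}W\neq0$, and $U_{\lambda,x,0}\subset U_{\lambda,y,0+}$. Finally, $U_{\lambda,x,0}$ is $K_x$-conjugate to $U_{\xi,x,0}$.
\end{proof}

\subsection{Jacquet modules}

Let $V$ be a representation of $\tilde G$, and $U$ the unipotent radical of a parabolic subgroup. A vector $v$ has nonzero image in the Jacquet module $V_U$ if and only if $e_Nv\neq0$ for every compact open subgroup $N\subset U$. We call $V$ \emph{cuspidal} if $V_U=0$ whenever $U\neq1$. For irreducible complex representations, this is the same as supercuspidal.

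Fix $M=M_\lambda$. A point $z\in\B(M)$ is \emph{generic} if no affine root with $\dot\psi(\lambda)\neq0$ vanishes at $z$. In this case,
$$U_{\pm\lambda,z,0}=U_{\pm\lambda,z,0+},\qquad G_{z,0}=U_{\lambda,z,0}\,M_{z,0}\,U_{-\lambda,z,0}.$$
Also $\aaa_\lambda$ is tangent to the facet of $z$, so $T_z=T_z(M)$ by Proposition \ref{Germs}(2).

A vector $v\in V$ is \emph{$M$-cuspidal} (along $z+\aaa_\lambda$) if $e_Yv=0$ for every group $Y=U_{\eta,z,0}\cap\tilde M$, where $\eta\notin\aaa_\lambda$ is a ray from $z$ in $\B(M)$. Such vectors form a subspace which is stable under $\tilde M_{z,0}$, and under averaging over $U_{\pm\lambda,z',0}$ for $z'\in z+\aaa_\lambda$.

\begin{prop}\label{Tangent}
Let $z$ be generic, and let $\sigma=i_z(\tau)\in\Irr(K_z)$ be polystable. Let $w\in V[\sigma]$ be $M$-cuspidal and fixed by $U_{-\lambda,z,0}$. If $e_{\sigma'}w\neq0$ for a polystable type $(y,\sigma')$ with $y\neq z$, then the germ $\xi$ from $z$ to $y$ lies in $\aaa_\lambda$.
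\end{prop}
\begin{proof}
Represent $\xi$ in an apartment of $\B(M)$, and let $z'=z+\delta\xi$ with $\delta>0$ small. By Proposition \ref{Intertwine}, the $K_{z'}$-span of $w$ has an irreducible quotient $\sigma''$ with nonzero $U_{\xi,z,0}$-invariants. It contains $\sigma$, so it is polystable by Corollary \ref{Move}. Since $U_{\pm\lambda,z',0+}=U_{\pm\lambda,z,0}$, it has invariants under both of these groups. Thus its $U_{-\lambda,z,0}$-invariants are irreducible under $\tilde M_{z',0+}\subset\tilde M_{z,0}$, and are generated by the image of $w$.

If $\xi\notin\aaa_\lambda$, these invariants are therefore killed by $e_Y$, where $Y=U_{\xi,z,0}\cap\tilde M$. But $C_{0+}(\sigma'')$ is convex and contains $\xi$ and $-\lambda$, so it contains $\xi-c\lambda$. For large $c$, this says that $\sigma''$ has nonzero invariants under $U_{\xi-c\lambda,z',0+}=U_{-\lambda,z,0}Y$, a contradiction.
\end{proof}

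Let $z$ be generic. The affine roots with $\dot\psi(\lambda)\neq0$ cut out a locally finite family of hyperplanes in $z+\aaa_\lambda$. Moving $\lambda$ within its face, which changes none of the groups, we may assume that no point of the line $z+\R\lambda$ lies on two of these hyperplanes.

\begin{prop}\label{Cross}
With $z$ and $\lambda$ as above, let $\tau\in\Irr(\tilde M_{z,0+})$ be polystable. Let $v\neq0$ be an $M$-cuspidal vector of $V[i_z(\tau)]$, fixed by $U_{\lambda,z,0}$. Then, for every generic $z'\in z+\R_{\geq0}\lambda$, the vector $e_{U_{\lambda,z',0}}v$ is a nonzero element of $V[i_{z'}(\tau)]$. In particular, $v$ has nonzero image in $V_{U_\lambda}$.
\end{prop}
\begin{proof}
The groups $U_{\lambda,z',0}$ exhaust $U_\lambda$, so the last assertion follows from the first. Nothing changes between hyperplanes, and averaging preserves $M$-cuspidality. It therefore suffices to cross a single hyperplane $\mathcal H$, at a point $z_0$. Let $z_-=z_0-\delta\lambda$ with $\delta>0$ small, and let $z_+$ be its mirror image in $\mathcal H$. Put $\sigma_\pm=i_{z_\pm}(\tau)$, which is polystable by Proposition \ref{Levi}, and put
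$$N=U_{\lambda,z_0,0}=U_{\lambda,z_+,0},\qquad N^-=U_{-\lambda,z_0,0}=U_{-\lambda,z_-,0},\qquad N_1=U_{\lambda,z_-,0}.$$
We are given an $M$-cuspidal vector $0\neq v\in V[\sigma_-]^{N_1}$, and we must show that $0\neq e_Nv\in V[\sigma_+]$.

Let $w=e_{N^-}v$. By Proposition \ref{iInd} and Schur's lemma, $e_{N_1}w=cv$ with $c\neq0$. So $e_Nw=c\,e_Nv$. Let $W$ be the $K_{z_+}$-span of $w$. The vector $w$ is $\tau$-isotypic and fixed by $U_{-\lambda,z_+,0}\subset N^-$. Hence $W^N\subset V[\sigma_+]$ by Proposition \ref{iInd}(2), and $W^N$ is the $\tilde M_{z,0+}$-span of $e_Nw$. It remains to prove that $W^N\neq0$.

Suppose not. Then the average of $e_{\sigma_-}uw$ over $u\in N$ is zero, while its average over $N_1$ is $cv$. So $e_{\sigma_-}uw\neq0$ for some $u\in N\setminus N_1$. In other words $e_{\sigma'}w\neq0$, where $\sigma'={}^{u^{-1}}\sigma_-$ is polystable at the point $y=u^{-1}z_-\neq z_-$. By Proposition \ref{Tangent}, the germ from $z_-$ to $y$ lies in $\aaa_\lambda$.

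We locate $y$. Let $B\ni z_-$ be a small open half-ball in $z+\aaa_\lambda$, centered at $z_0$ and bounded by a disc $D\subset\mathcal H$. Then $B$ lies in the facet of $z_-$. The disc $D$ lies in the facet of $z_0$, so it is fixed by $N$ and $N^-$. Choose an apartment $\A'$ containing $B$ and $y$. The segment from $z_-$ to $y$ starts in $B$, so $y$ lies in the affine span of $B$ in $\A'$. Since $u$ fixes $D$, the points $y$ and $z_-$ are equidistant from each point of $D$. Hence $y$ is the mirror image of $z_-$ across $D$, in this span.

By (S4), some $g\in G_{z_-,0}$ fixes $B$ and carries $\A'$ to the original apartment. Then $gy=z_+$. Write $g=an$, with $a\in N_1M_{z_-,0}$ and $n\in N^-$. As $a$ fixes $z_+$, we have $ny=z_+$. Thus $h=nu^{-1}$ fixes $D$ and sends $z_-$ to $z_+$. Being affine on closed facets, $h$ agrees on $B$ with the reflection in $\mathcal H$. So it carries $\aaa_\lambda\subset T_{z_-}$ onto $\aaa_\lambda\subset T_{z_+}$. It follows that $\sigma''={}^h\sigma_-={}^n\sigma'\in\Irr(K_{z_+})$ has $\lambda\in C_{0+}(\sigma'')$, that is, $\sigma''^{\,N}\neq0$. But $n$ fixes $w$, so $e_{\sigma''}w=n\,e_{\sigma'}w\neq0$. Thus $\sigma''$ occurs in $W$, and $W^N\neq0$, a contradiction.
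\end{proof}

\subsection{Induced representations}

For a representation $V$ of $\tilde G$ and $x\in\B$, let $V_x$ be the sum of the $V[\sigma]$, over all polystable types $(x,\sigma)$. Then $gV_x=V_{gx}$ for $g\in\tilde G$.

\begin{prop}\label{Cusp}
If $V$ is cuspidal, then $e_{U\cap G_x}V_x=0$ for every $x\in\B$ and the unipotent radical $U$ of every proper parabolic subgroup.
\end{prop}
\begin{proof}
For a polystable type $(x,\sigma)$, let $E(x,\sigma)$ be the set of germs in $C_{0+}(\sigma)$ which are tangent to the facet of $x$. The tangent germs form a flat, which lies in every apartment through $x$, so each has a unique opposite. Since $C_{0+}(\sigma)$ is convex and completely reducible, $E(x,\sigma)$ is a vector space. Since $C_{0+}(\sigma)$ is saturated, $E(x,\sigma)=\aaa_\lambda$ for a generic element $\lambda$ of it. Put $M=M_\lambda$. Then $x$ is generic in $\B(M)$, and $\sigma=i_x(\tau)$ with $\tau$ polystable.

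Among the polystable types occurring in $V$, take one with $\dim E(x,\sigma)$ maximal. We claim that every $v\in V[\sigma]^{U_{\lambda,x,0}}$ is $M$-cuspidal. If not, there is a ray $\eta\notin\aaa_\lambda$ in $\B(M)$, which we may take $\succeq\lambda$, with $e_{U_{\eta,x,0}}v\neq0$. Let $x'=x+\delta\eta$ with $\delta>0$ small. The $K_{x'}$-span of $v$ has a constituent $\sigma'$ with nonzero $U_{\eta,x,0}$-invariants. It contains $\sigma$, so it is polystable by Corollary \ref{Move}. Both $\eta$ and $\aaa_\lambda$ are tangent to the facet of $x'$. We have $\eta\in C_{0+}(\sigma')$ by \eqref{move}. We also have $\aaa_\lambda\subset C_{0+}(\sigma')$, because $U_{\nu,x',0+}=U_{\nu,x,0+}$ for $\nu\in\aaa_\lambda$. So $\dim E(x',\sigma')>\dim E(x,\sigma)$, and this contradiction proves the claim.

Proposition \ref{Cross} now gives $V_{U_\lambda}\neq0$, so $\lambda=0$. Hence $E(x,\sigma)=0$ for every polystable type in $V$. The claim therefore applies to all of them, with $M=G$, and this is the assertion.
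\end{proof}

\begin{thm}\label{Decomp}
Every cuspidal representation $V$ of $\tilde G$ satisfies $V=\bigoplus_{x\in\B}V_x$.
\end{thm}
\begin{proof}
Let $(y,\sigma')$ be a polystable type. By Propositions \ref{Intertwine} and \ref{Cusp}, $e_{\sigma'}V_x=0$ for all $x\neq y$. Hence the sum of the $V_x$ is direct. It is a subrepresentation, and the quotient of $V$ by it contains no polystable type. By Theorem \ref{Exist}, the quotient is zero.
\end{proof}

\begin{defn}
A \emph{cuspidal type} for $\tilde G$ is a pair $(x,\rho)$, with $x\in\B$ and $\rho\in\Irr(\tilde G_x)$, such that:
\begin{itemize}
\item the irreducible constituents of $\rho|_{K_x}$ are polystable;
\item $\rho^{U\cap G_x}=0$, for the unipotent radical $U$ of every proper parabolic subgroup.
\end{itemize}
\end{defn}

The group $\tilde G_x$ is compact modulo a finitely generated central subgroup of $\tilde G$. So $\rho$ is finite-dimensional, by the Nullstellensatz. We can now state the main result.

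\begin{thm}\label{Main}
The map $(x,\rho)\mapsto\cInd_{\tilde G_x}^{\tilde G}\rho$ is a bijection from the $G$-conjugacy classes of cuspidal types onto the isomorphism classes of irreducible $\epsilon$-genuine cuspidal representations of $\tilde G$. In particular, every irreducible cuspidal representation of $\tilde G$ is compactly induced from an open subgroup which is compact modulo the center.
\end{thm}
\begin{proof}
Let $(x,\rho)$ be a cuspidal type, and write $V=\cInd_{\tilde G_x}^{\tilde G}\rho=\bigoplus_{g\in\tilde G/\tilde G_x}g\rho$. For $U\neq1$, the summand $g\rho$ is killed by $e_{U\cap G_{gx}}$. So $V$ is cuspidal. Since $g\rho\subset V_{gx}$, Theorem \ref{Decomp} shows that $V_{gx}=g\rho$, and that $V_y=0$ for $y\notin Gx$. Thus $V$ determines $(x,\rho)$ up to conjugacy. A subrepresentation $W\subset V$ is cuspidal, so it is the sum of the spaces $W_{gx}=gW_x$. As $W_x$ is $0$ or $\rho$, the representation $V$ is irreducible.

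Conversely, let $V$ be irreducible and cuspidal, and choose $x$ with $V_x\neq0$. By Theorem \ref{Decomp} and irreducibility, $V=\bigoplus_{g\in\tilde G/\tilde G_x}gV_x=\cInd_{\tilde G_x}^{\tilde G}V_x$. A proper nonzero subrepresentation of $V_x$ would induce one of $V$, so $V_x$ is irreducible. By Proposition \ref{Cusp}, $(x,V_x)$ is a cuspidal type. For the last assertion, note that $\mu$ acts on any irreducible representation through a character.
\end{proof}

When $p\nmid\#\mu$, the group $G_{x,0+}$ lifts uniquely to $\tilde G$, and the representation $\epsilon\boxtimes1$ of $K_x$ is polystable. A cuspidal type containing it sits at a vertex, and its restriction to $\tilde G_{x,0}/G_{x,0+}$ is cuspidal. These are the inducing data of \cite{HW}, so the classification given there is the depth zero case of Theorem \ref{Main}.

\subsection{Bernstein components}

In this subsection, $R=\C$.

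\begin{thm}\label{Types}
Let $M$ be a Levi subgroup of $G$, and $\pi$ an irreducible supercuspidal representation of $\tilde M$. There are a compact open subgroup $J\subset\tilde G$ and $\kappa\in\Irr(J)$ with the following property. For every representation $V$ of $\tilde G$ and every parabolic subgroup $MU$, the representation $V$ contains $\kappa$ if and only if $V_U$ has a subquotient which is an unramified twist of $\pi$.
\end{thm}

The irreducible representations with inertial support $[\tilde M,\pi]$ are those which satisfy the last condition for some $U$. So $(J,\kappa)$ is a type for this Bernstein component, in the sense of Bushnell--Kutzko \cite{BK2}.

\begin{proof}
Write $M=M_\lambda$. By Theorem \ref{Main} for $\tilde M$, we have $\pi=\cInd_H^{\tilde M}\rho$, where $H$ is the stabilizer in $\tilde M$ of an affine space $z+\aaa_\lambda$ and $\rho$ is a cuspidal type. We take $z$ generic. Let $L\subset H$ be the subgroup on which all unramified characters of $M$ are trivial. It is compact and open in $\tilde M$, it fixes $z+\aaa_\lambda$ pointwise, and $H/L$ is abelian. Fix an irreducible constituent $\rho_0$ of $\rho|_L$. For generic $z'\in z+\aaa_\lambda$, put
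$$J_{z'}=K_{z'}L=U_{-\lambda,z',0}\,L\,U_{\lambda,z',0},\qquad\kappa_{z'}=i(\rho_0)\in\Irr(J_{z'}).$$
We take $(J,\kappa)=(J_z,\kappa_z)$. By Proposition \ref{Indep}, this pair does not depend on the parabolic subgroup. So we may assume that $U=U_\lambda$, with $\lambda$ as in Proposition \ref{Cross}. By Proposition \ref{iInd}(2), $V$ contains $\kappa_{z'}$ if and only if it has a $\rho_0$-isotypic vector which is fixed by one of the groups $U_{\pm\lambda,z',0}$, and has nonzero average over the other.

Suppose that $V$ contains $\kappa_z$. By Proposition \ref{iInd}(3) and Clifford theory, $\kappa_z|_{K_z}$ is a sum of representations $i_z(\tau)$, where $\tau$ occurs in $\rho_0$ and so is polystable. For one such $\tau$, choose a $\rho_0$-isotypic vector $0\neq v\in V[i_z(\tau)]$ fixed by $U_{\lambda,z,0}$. It is $M$-cuspidal, since $\rho$ is a cuspidal type. By Proposition \ref{Cross}, $V_U$ contains $\rho_0$. Moreover, for generic $z'$ on the ray $z+\R_{\geq0}\lambda$, the vector $e_{U_{\lambda,z',0}}v\in V[i_{z'}(\tau)]$ has nonzero average over $U_{-\lambda,z',0}$, by Proposition \ref{iInd}(1). So $V$ contains $\kappa_{z'}$. The same argument, run from $z'$ in the direction $-\lambda$, shows that $V$ contains $\kappa_z$ whenever it contains $\kappa_{z'}$.

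Suppose that $V_U$ contains $\rho_0$, and choose a $\rho_0$-isotypic $v\in V$ with nonzero image in $V_U$. For generic $z'$ far out on the ray, $v$ is fixed by $U_{-\lambda,z',0}$, and $e_{U_{\lambda,z',0}}v\neq0$. So $V$ contains $\kappa_{z'}$, and hence $\kappa_z$.

Thus $V$ contains $\kappa$ if and only if $V_U$ contains $\rho_0$, that is, if and only if some irreducible subquotient $\pi'$ of $V_U$ contains $\rho_0$. Unramified twists of $\pi$ do contain $\rho_0$. Conversely, if $\pi'$ contains $\rho_0$, then it is a quotient of $\cInd_L^{\tilde M}\rho_0$, and so is cuspidal. By the proof of Theorem \ref{Main}, $\pi'=\cInd_H^{\tilde M}\rho'$, with $\rho'$ irreducible and containing $\rho_0$. An eigenvector for $H/L$ in $\Hom_L(\rho,\rho')$ gives $\rho'\cong\rho\otimes\chi$. The character $\chi$ of $H/L$ extends to an unramified character of $M$, and $\pi'\cong\pi\otimes\chi$.
\end{proof}

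\section{The Metaplectic Group}

We keep $R=\C$, and begin with a comparison between a cover and its linear quotient. For covers of degree prime to $p$, it answers part (2) of a question of Prasad \cite[\S4]{Pra}.

\begin{prop}\label{Transfer}
Suppose that $p\nmid\#\mu$, and that $\tilde G$ splits over every $G_x$. Choose a splitting at one point $x$ in each $G$-orbit on $\B$. Then
$$\cInd_{G_x}^G\rho\longmapsto\cInd_{\tilde G_x}^{\tilde G}(\epsilon\boxtimes\rho),$$
where $(x,\rho)$ runs over the cuspidal types for $G$ at these points, is a bijection from the irreducible supercuspidal representations of $G$ onto the $\epsilon$-genuine ones of $\tilde G$.
\end{prop}
\begin{proof}
A pro-$p$ group has no nontrivial continuous homomorphism to $\mu$. So the chosen splitting agrees with the canonical one on every $U\cap G_x$. It follows that $(x,\rho)$ is a cuspidal type for $G$ if and only if $(x,\epsilon\boxtimes\rho)$ is one for $\tilde G$. Now apply Theorem \ref{Main} to both groups.
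\end{proof}

Let $F$ be a finite extension of $\mathbb{Q}_p$, let $G=Sp_{2n}(F)$, and let $\tilde G=Mp_{2n}$ be the metaplectic double cover, with $\epsilon$ the sign character.

\begin{thm}
For every prime $p$, including $p=2$, each genuine irreducible supercuspidal representation of $Mp_{2n}$ is compactly induced from the preimage of a maximal parahoric subgroup of $Sp_{2n}(F)$. If $p$ is odd, these representations correspond bijectively to the irreducible supercuspidal representations of $Sp_{2n}(F)$, by the recipe of Proposition \ref{Transfer}.
\end{thm}
\begin{proof}
Since $Sp_{2n}$ is simply connected, each $G_x$ is a parahoric subgroup, and lies in a maximal one. The first assertion follows from Theorem \ref{Main} and induction in stages. For odd $p$, the cover splits over every maximal parahoric subgroup \cite[Proposition 4.1]{HW}, hence over every $G_x$. So Proposition \ref{Transfer} applies.
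\end{proof}

Howard and Weissman obtained such a bijection in depth zero. The one above covers all depths.

\end{document}
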